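\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FL}{\mathrm{FL}}
\newcommand{\FFL}{\mathrm{FFL}}
\newcommand{\FFFL}{\mathrm{FFFL}}
\newcommand{\Diam}{\mathrm{Diam}}
\newcommand{\iv}{^{-1}}
\newcommand{\geo}[1]{\underline{#1}}
\newcommand{\PT}[1]{$\{$#1$\}$}

\begin{document}

\title{Filling length and the space complexity of the word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

An algorithm for the word problem needs memory, and a loop in a Cayley complex needs room to be contracted. In this paper we show that these two kinds of space agree once one is allowed to enlarge the group.

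Let $G=\langle Y\mid R\rangle$, where $Y$ is finite. A word is {\it null} if it represents $1$. An {\it $R$-rewriting} is a sequence of words, each obtained from the previous one by inserting or deleting a subword $yy\iv$ ($y\in Y^{\pm1}$) or $\rho^{\pm1}$ ($\rho\in R$). Its {\it space} is the greatest length of a word in it, and its {\it time} is the number of steps.

Suppose that $R$ is finite. The {\it filling length} of a null word is the least space of a rewriting of it to the empty word. The maximum over null words of length $\le n$ is Gromov's function $\FL_G(n)$ \cite{Gr}. If cyclic shifts are allowed as well, one gets the function $\FFL_G$. If one may also split a word in two, and counts the total length of the pieces, one gets $\FFFL_G$ \cite{BR}. The {\it area} of a null word is the least number of relators used in such an $R$-rewriting, and it gives the Dehn function $\delta_G$. Finally, let $N_d(R)$ be the subgroup of the free group generated by all $g\rho g\iv$ with $\rho\in R$ and $|g|+|\rho|\le d$. The {\it isodiametric function} $\Diam_G(n)$ is the least $d$ such that $N_d(R)$ contains all null words of length $\le n$.

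We write $f\preceq g$ if $f(n)\le cg(cn)+cn$ for some $c$ and all $n\ge1$, and $f\sim g$ if $f\preceq g$ and $g\preceq f$. Up to $\sim$, the five functions do not depend on the finite presentation, and $\Diam_G$ is the usual intrinsic diameter function of van Kampen diagrams (see \cite{Bir}, \cite[Section 2]{DR}). By \cite{GR} and \cite{BR}, there is $C=C(G)$ such that
\begin{equation}\label{known}
\FFFL_G(n)\le\FFL_G(n)\le\FL_G(n)\le C^{\Diam_G(n)+n},\qquad \delta_G(n)\le C^{\FFFL_G(n)}.
\end{equation}

Birget, Olshanskii, Rips and Sapir \cite{BORS} proved that a finitely generated group has word problem in $NP$ iff it embeds in a finitely presented group with polynomial Dehn function; see \cite{W} for sharper bounds. Birget \cite[Section 5]{Bir} conjectured the analogous statement for space: the word problem can be solved by a symmetric Turing machine in space $f$ iff the group embeds in a finitely presented group with $\FL\preceq f$ (see also \cite{Ril2}). The closest earlier result is due to Olshanskii \cite[Theorem 1.2]{O}. He embedded every group whose word problem is decided by a deterministic Turing machine ($DTM$) with space function $f$ in a finitely presented group with $\FFFL\sim f$. This says little about $\FL$, which can be exponential when $\FFFL$ is linear \cite{BR}. As far as we know, Birget's conjecture has remained open even for polynomial bounds.

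Our main theorem controls all three functions at once. As in \cite{O}, the {\it space function} $f(n)$ of a machine is the greatest space needed by an accepted input of length $\le n$. Nothing is required of the other inputs, and $f$ need not be constructible or superadditive.

\begin{theorem}\label{main}
Let $H$ be a finitely generated group whose word problem is accepted by a $DTM$ with space function $f$. Then $H$ is an undistorted subgroup of a finitely presented group $G$ with
$$\FL_G\sim\FFL_G\sim\FFFL_G\sim f.$$
\end{theorem}

Together with Reingold's theorem \cite{Rei}, this proves Birget's conjecture and shows that the hypothesis of Theorem \ref{main} cannot be weakened.

\begin{theorem}\label{birget}
Let $H$ be a finitely generated group and $f(n)\ge n$ a non-decreasing function. The following are equivalent.
\begin{enumerate}
\item The word problem of $H$ is accepted by a $DTM$ in space $\preceq f$.
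\item It is accepted by a symmetric Turing machine in space $\preceq f$.
\item $H$ is a subgroup of a finitely presented group $G$ with $\FFL_G\preceq f$.
\item $H$ is an undistorted subgroup of a finitely presented group $G$ with $\FL_G\preceq f$.
\end{enumerate}
\end{theorem}

In particular, $PSPACE$ corresponds to polynomial filling length and linear space to linear filling length. We do not know whether $\FFFL$ can be added to this list, because splitting a word is not a reversible operation.

The realization problem, treated for $\FFFL$ in \cite[Theorem 1.4]{O}, has a complete answer for the other two functions.

\begin{cy}\label{realiz}
Up to equivalence, the functions $\FL_G$ of finitely presented groups, the functions $\FFL_G$, and the space functions of $DTM$s form one and the same class.
\end{cy}

Time can be controlled together with space. We do not try to optimize the degree in the next statement.

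\begin{theorem}\label{time}
If the word problem of $H$ is accepted by a polynomial time $DTM$ with space function $f$, then $H$ is an undistorted subgroup of a finitely presented group with polynomial Dehn function and $\FL\preceq f$.
\end{theorem}

The same method identifies the complexity measure that corresponds to diameter. It is deterministic time.

\begin{theorem}\label{diam}
Let $H$ be a finitely generated group and $f(n)\ge n$ a non-decreasing function. The word problem of $H$ is accepted by a $DTM$ in time $2^{g}$ for some $g\preceq f$ iff $H$ is a subgroup of a finitely presented group $G$ with $\Diam_G\preceq f$. The subgroup can be taken undistorted.
\end{theorem}

Gromov \cite[5.C]{Gr}, who also credits Casson, asked whether $\FL$ and $\Diam$ can differ; the question is repeated in \cite[Section 1]{BR}. They can, and both exponential bounds in (\ref{known}) are attained by a single group. Thus the double exponential inequality of Cohen and Gersten \cite{Co,Ge} is sharp.

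\begin{theorem}\label{gap}
There is a finitely presented group $G$ with $\Diam_G\sim n$, $\FL_G\sim\FFFL_G\sim2^n$ and $\delta_G\sim2^{2^n}$.
\end{theorem}

All the embeddings come from the following statement, in which $H$ need not have solvable word problem.

\begin{theorem}\label{transfer}
Let $H=\langle Y\mid R\rangle$, where $Y$ is finite and $R$ is accepted by a $DTM$ in linear space. Then $H$ is an undistorted subgroup of a finitely presented group $G$, whose generators include $Y$, such that
\begin{enumerate}
\item[(a)] every $w\in R$ has filling length $O(|w|)$ in $G$;
\item[(b)] every null word of $G$ of length $n$ can be rewritten to the empty word in space $O(n)$ using the relators of $G$ and the null words of $H$.
\end{enumerate}
\end{theorem}

In the $S$-machine groups of \cite{BORS,O}, a step of a computation is a conjugation, and the proof in \cite{O} uses cyclic shifts to discard the conjugating letters. Here a step $x\to x'$ is a multiplication by an element $t_xt_{x'}\iv$. Such products telescope, so nothing accumulates along a computation.

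The outline of the construction is Higman's: benign subgroups, their joins, and the rope trick (\cite{Hig}, \cite[IV.7]{LS}). Configurations are coded by conjugates of one letter, as in \cite{Hig,AC}. The two copies of a relator in Lemma \ref{machine} recall the two-disc scheme of \cite{OS,O}, and the use of Thompson's groups to handle tapes goes back to \cite{MT}. We also use Craig's padding \cite{Cr}, lower bounds on area from central extensions \cite{BMS}, and computation in finite simple groups \cite{MR,Bar}. The lower bound in Theorem \ref{main} passes through the Dehn function, as in \cite{O}. The main work is to show that every step of our construction changes lengths only linearly, for all elements and not just for those coming from correct computations.

\medskip

{\bf Conventions.} We write $|w|$ for the length of a word, $|g|_K$ for the length of an element of a finitely generated group $K$, and $\geo{g}$ for a shortest word representing $g$. The symbol $O(n)$ means at most $Cn+C$, where $C$ depends only on the fixed groups and machines. Clauses in braces \PT{like this} are needed only for Theorem \ref{time}. They are to be read under the extra assumption that the linear space machine for $R$ runs in polynomial time.

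\section{Machines}

\subsection{Definitions}

Let $F$ be a free group with a finite basis $Z$. A {\it stack machine} has $k$ stacks, finitely many states and finitely many rules. A {\it configuration} is a tuple $x=(q;v_1,\dots,v_k)$, where $q$ is a state and the $v_j$ are binary words. Its {\it size} is $|x|=\sum|v_j|$.

A rule $\theta$ has a label in $Z\cup\{1\}$, changes a state $q$ to a state $q'\ne q$, and specifies words $\alpha_j,\beta_j$ for each $j$. It is either {\it open} on the $j$-th stack and replaces $\alpha_jv$ by $\beta_jv$ for any $v$, or {\it closed} and applies only when this stack is exactly $\alpha_j$, replacing it by $\beta_j$. In particular, a rule can test whether a stack is empty.

The graph $\Omega$ has the configurations as vertices. Every application of $\theta$ gives a {\it $\theta$-edge} carrying the label of $\theta$. Paths may cross edges in either direction, so the label of a path is an element of $F$. Since $q\ne q'$, distinct $\theta$-edges have no common vertices. In the construction below we allow $q=q'$. Such a rule can be replaced by two rules passing through a new state. This only subdivides edges and adds isolated vertices, which does not affect Lemma \ref{machine}.

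\subsection{A machine for the relators}

Fix $Y$ and $R$ as in Theorem \ref{transfer}. Let $Z$ consist of letters $y_1,y_2$ for all $y\in Y^{\pm1}$. For a word $w$ over $Y^{\pm1}$, let $w_i$ be its copy in the letters $y_i$; it is a positive word in $Z$. Put
$$R_0=\langle w_1w_2\iv\mid w\in R\rangle\le F.$$

\begin{lemma}\label{machine}
There are a stack machine and a configuration $o$ with the following properties.
\begin{enumerate}
\item The labels of the closed paths at $o$ form the subgroup $R_0$.
\item Suppose that a path with label $u$ goes from $x$ to $x'$, and $n=|x|+|u|_F$. Then there is a path \PT{of length polynomial in $n$} from $x$ to $x'$ with label $u$ whose vertices have size $O(n)$ and whose initial subpaths have labels of length $O(n)$.
\item Every vertex $x$ in the component of $o$ is joined to $o$ by a path whose label has length $O(|x|)$.
\end{enumerate}
\end{lemma}

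\proof We may assume that $R$ contains the empty word. Code the letters $y\in Y^{\pm1}$ by binary blocks $\bar y$ of equal length, and let $\bar w$ consist of the codes of the letters of $w$ in reverse order. By tape compression, the set $\bar R=\{\bar w\mid w\in R\}$ is accepted \PT{in polynomial time} by a one-tape $DTM$ which stays on the squares of its input, recognizes their ends, and keeps the input on a read-only track. Code its tape symbols by blocks of $\ell$ bits, the first bit being the input bit.

Our machine has an {\it input}, a {\it left} and a {\it right} stack, and two special states $q_1,q_2$. Write $(q_i;v)$ for the configuration with $v$ on the input stack and the other stacks empty, and put $o=(q_1;\emptyset)$. Rules entering or leaving the states $q_1,q_2$ involve only such configurations in these states. The rules with non-trivial labels are
$$(q_i;v)\to(q_i;\bar yv)\quad\text{with label }y_i\qquad(i=1,2;\ y\in Y^{\pm1}).$$
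The other rules have label $1$ and form a deterministic program. It sends $(q_1;\emptyset)$ directly to $(q_2;\emptyset)$. Started at any other $(q_1;v)$, it does the following.
\begin{itemize}
\item It {\it loads} the input, turning its bits one by one into blocks on the left stack.
\item It simulates the $DTM$, keeping the two halves of the tape on the left and right stacks.
\item If the $DTM$ accepts, it moves all blocks to the left stack, {\it unloads} them one by one by returning their first bits to the input stack, and enters $q_2$.
\end{itemize}
Loading and unloading require the right stack to be empty. No rule with label $1$ leaves $q_2$.

Call a component of the subgraph of edges with label $1$ a {\it cluster}. We need three observations.

(i) Give each bit of the input stack weight $\ell$ and all other bits weight $1$. The total weight is constant on a cluster.

(ii) A cluster contains configurations $(q_i;v)$ for at most one word $v$. Indeed, in such a cluster the left and right stacks consist of whole blocks. Read the first bits of the left stack from bottom to top, then those of the right stack from top to bottom, and then the input stack. No rule with label $1$ changes the resulting word.

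(iii) The vertices $(q_1;v)$ and $(q_2;v)$ lie in the same cluster iff $v\in\bar R$. Indeed, at most one edge with label $1$ leaves each vertex, and none leaves $(q_2;v)$. So the program leads to $(q_2;v)$ from every vertex of its cluster.

\PT{Add a clock made of $\nu$ pairs of stacks, where $(n+1)^\nu-1$ bounds the time of the $DTM$ on accepted inputs of length $n\ge1$. A loading step pushes one bit on the first stack of each pair, and an unloading step pops one bit from each pair. The state stores a direction for each pair, initially from the first stack to the second. Each simulated step also transfers one bit in the first pair where this is possible in the stored direction, and reverses the directions of the preceding pairs. If there is no such pair, the program stops. The clock allows $(n+1)^\nu-1$ steps on an input of length $n$, and fewer than $(s+1)^\nu$ steps from an arbitrary configuration of size $s$. Observations (i)--(iii) remain true with weight $\ell+\nu$ for input bits. Now the program stops in polynomial time from every configuration, so the diameter of a cluster is polynomial in its weight.}

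Collapse each cluster to a point. By (ii), no two edges of the resulting graph $\bar\Omega$ with the same label have the same initial vertex or the same terminal vertex. By (iii), the component of $o$ in $\bar\Omega$ consists of two copies of the tree of words over $Y^{\pm1}$, labelled by the $y_1$ and the $y_2$, and glued at the vertices $w\in R$. This gives (1). Together with (i) it gives (3).

For (2), project the path to $\bar\Omega$ and remove backtracking. What remains has exactly $|u|_F$ edges. Lift it to $\Omega$, using shortest paths inside the clusters. The weight changes only along these $|u|_F$ edges, each time by a bounded amount. \endproof

\subsection{Rules as orbits}

Let $\Phi$ be Thompson's group (usually denoted by $F$) acting on $[0,1]$. We use two facts about it.

\begin{itemize}
\item[(T1)] $\Phi$ is finitely presented and has quadratic Dehn function \cite{Gu}. A group with quadratic Dehn function has simply connected asymptotic cones \cite{Pa}, and a group with simply connected asymptotic cones has linear filling length \cite{Ril1}. So $\FL_\Phi$ is linear.
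\item[(T2)] Up to bounded factors, $|g|_\Phi$ is the number of carets in the reduced tree diagram of $g$ \cite{BCS}.
\end{itemize}

Identify a binary word $v$ with the dyadic number $0.v1\in(0,1)$. Then $M=\Phi^k$ acts on the set $V$ of $k$-tuples of binary words. Code the states by binary words $\bar q$ of equal length, and identify $(q;v_1,\dots,v_k)$ with $(\bar qv_1,\dots,\bar qv_k)\in V$. This changes sizes by a constant. The other points of $V$ are added to $\Omega$ as isolated vertices.

\begin{lemma}\label{orbits}
\begin{enumerate}
\item For $g\in M$ we have $|go|=O(|g|_M)$, and every $x\in V$ equals $go$ for some $g$ with $|g|_M=O(|x|)$.
\item The stabilizer $M_o$ of $o$ is finitely generated and undistorted in $M$.
\item For every rule $\theta$ there are an edge $e_\theta$ and an endomorphism $\iota_\theta$ of $M$ such that the $\theta$-edges are exactly the edges $\iota_\theta(p)e_\theta$, $p\in M$. An edge starting at $x$ is obtained with $|p|_M=O(|x|)$.
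\end{enumerate}
\end{lemma}

\proof (1) A generator of $\Phi$ is piecewise of the form $\xi\mapsto2^i\xi+d$ with $d$ dyadic, so it changes lengths of words by a bounded amount. The point $0.v1$ is a breakpoint of a tree with $|v|+1$ carets. Pair this tree with one that has the same number of leaves, as many of them lying to the left of $1/2$ as the first tree has to the left of $0.v1$. By (T2), we get an element of length $O(|v|)$ taking the empty word to $v$.

(2) The stabilizer of $1/2$ in $\Phi$ is $\Phi\times\Phi$, and it is undistorted by (T2). The group $M_o$ is conjugate to its $k$-th power.

(3) The words with prefix $\alpha$ are the dyadic points in the interior of a standard dyadic interval. For $g\in\Phi$, let $g_\alpha$ be the copy of $g$ supported on this interval, so that $g_\alpha(\alpha v)=\alpha g(v)$. Since $q\ne q'$, the intervals of $\bar q\alpha_j$ and $\bar q'\beta_j$ have disjoint interiors. On the $j$-th factor of $M$, let $\iota_\theta$ be $g\mapsto g_{\bar q\alpha_j}g_{\bar q'\beta_j}$ if $\theta$ is open on the $j$-th stack, and trivial otherwise. Let $e_\theta$ be the $\theta$-edge starting at $(q;\alpha_1,\dots,\alpha_k)$. The claim follows from the proof of (1). \endproof

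\section{Groups and rewritings}

\subsection{Rewriting in HNN extensions}

Let $K$ and $Q$ be finitely generated groups. Let $L\le K$ be a subgroup with a generating set $\Lambda$, finite unless stated otherwise, and let $\varphi\colon L\to Q$ be a homomorphism.

\begin{df}
The pair $(L,\varphi)$ is {\it controlled} if every $l\in L$ with $|l|_K\le n$ is a product of \PT{polynomially many} elements of $\Lambda^{\pm1}$ such that every initial product $l'$ satisfies
$$|l'|_K+|\varphi(l')|_Q=O(n).$$
If $Q$ is trivial, we say that $L$ is controlled.
\end{df}

If $L$ is finitely generated and undistorted, then $(L,\varphi)$ is controlled for every $\varphi$. Given finitely many pairs $(L_i,\varphi_i)$, consider the HNN extension
\begin{equation}\label{hnn}
\langle K\times Q,\ r_i\mid r_i\iv lr_i=l\varphi_i(l),\ l\in L_i\rangle.
\end{equation}
For each $\lambda\in\Lambda_i$ fix an {\it $r$-relator} of length $O(|\lambda|_K)$ expressing the relation with $l=\lambda$. Let $\mathcal R$ consist of the $r$-relators, the commutators of the generators of $K$ with those of $Q$, and all null words of $K$ and of $Q$.

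\begin{lemma}\label{pinch}
Suppose that all pairs $(L_i,\varphi_i)$ are controlled. Let $w$ be a word of length $n$ representing an element of $K\times Q$ in the group (\ref{hnn}). Then $w$ has an $\mathcal R$-rewriting of space $O(n)$ \PT{and polynomial time} to a word without stable letters, and to the empty word if $w=1$. In particular, $Q$ is undistorted.
\end{lemma}

\proof A {\it switch} replaces a subword without stable letters by another such word with the same value in $K\times Q$. If both have length $O(n)$, it takes space $O(n)$: sort the letters by commutators, and use one null word of $K$ and one of $Q$.

We omit the index $i$. Let $l\in L$, $|l|_K\le n$, and let $1=l_0,l_1,\dots,l_p=l$ be the initial products from the definition. The words
$$U_j=\geo{l_j}\ \geo{\varphi(l_j)}\ r\iv\ \geo{l_j\iv l}\ r$$
have length $O(n)$. One passes from $U_j$ to $U_{j+1}$ by two switches and one $r$-relator, which moves $l_j\iv l_{j+1}$ across $r\iv$. So $r\iv\geo{l}\,r$ and $\geo{l}\,\geo{\varphi(l)}$ can be rewritten to each other in space $O(n)$. The same follows for $r\,\geo{l}\,\geo{\varphi(l)}\,r\iv$ and $\geo{l}$.

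As long as the current word contains stable letters, Britton's lemma gives a subword $r\iv vr$ with $v=l$, or $rvr\iv$ with $v=l\varphi(l)$, where $l\in L$ and $v$ has no stable letters. Replace it by $\geo{l}\,\geo{\varphi(l)}$ or by $\geo{l}$, respectively. This subword has the same value as the subword $w'$ of the original word $w$ that begins and ends with the same two stable letters. The retraction onto $K$ killing $Q$ and the stable letters sends $w'$ to $l$. Hence $|l|_K\le|w'|$, and the new word has length at most $C|w'|$, with $C$ independent of the earlier steps.

Thus the current word is always obtained from $w$ by replacing disjoint subwords $w'$ by words of length at most $C|w'|$. So it has length $O(n)$, and each of the at most $n/2$ replacements takes space $O(n)$. If $w=1$, one more switch finishes the rewriting. \endproof

Call a finitely presented group {\it good} if it has linear filling length \PT{and polynomial Dehn function}. Free groups of finite rank and $\Phi$ are good, and so is a direct product of two good groups. Lemma \ref{pinch} with $Q=1$ gives

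\begin{cy}\label{good}
If $K$ is good and $A_1,\dots,A_m$ are finitely generated controlled subgroups, then $\langle K,s_1,\dots,s_m\mid [s_i,A_i]=1\rangle$ is good.
\end{cy}

We recall the normal form theorem \cite[IV.2]{LS} for this last group. An expression $g_0\sigma_1g_1\cdots\sigma_mg_m$, with $g_j\in K$ and $\sigma_j$ of the form $s_i^{\pm1}$, is {\it reduced} if it has no part $s_i^{\mp1}gs_i^{\pm1}$ with $g\in A_i$. A shortest word is reduced. Any other reduced expression of the same element has the form $h_0\sigma_1h_1\cdots\sigma_mh_m$ with the same $\sigma_j$, and
\begin{equation}\label{nf}
h_0\sigma_1\cdots h_{j-1}=g_0\sigma_1\cdots g_{j-1}\,\alpha_j\qquad(1\le j\le m),
\end{equation}
where $\alpha_j\in A_i$ if $\sigma_j=s_i^{\pm1}$.

\begin{rk}\label{central}
Let $c\in Q$ be central, and add the relations $[c,r_i]=1$ to (\ref{hnn}). The result is again an HNN extension of $K\times Q$, since $lc^j\mapsto l\varphi_i(l)c^j$ is an injective homomorphism on $L_i\times\langle c\rangle$. So $Q$ embeds in this group, and $c$ is central in it.
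\end{rk}

\subsection{Construction of the embedding}\label{constr}

We start with the group
$$\Gamma=\langle F\times M,\ t\mid [t,M_o]=1\rangle,$$
which is good by Lemma \ref{orbits}(2) and Corollary \ref{good}. For $x=go\in V$ put $t_x=gtg\iv$. The presentation shows that $\Gamma=E\rtimes M$, where $E$ is the free group with basis $Z\cup\{t_x\mid x\in V\}$, and $M$ fixes $Z$ and permutes the $t_x$ as it permutes $V$.

For an edge $e$ from $x$ to $x'$ with label $\zeta$, put $d_e=t_x\zeta t_{x'}\iv$. The product of the $d_e^{\pm1}$ along a path from $x$ to $x'$ with label $u$ is $t_xut_{x'}\iv$. Let $B$ be generated by all $d_e$, and $B_\theta$ by the $d_e$ for $\theta$-edges $e$.

Put $K_1=\Gamma\times M$ and identify $\Gamma$ with $\Gamma\times1$. Let $A_\theta\le K_1$ be generated by $d_{e_\theta}$ and the elements $(\iota_\theta(p),p)$, $p\in M$. This subgroup is finitely generated. By Lemma \ref{orbits}(3),
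\begin{equation}\label{Atheta}
A_\theta=\{\beta\cdot(\iota_\theta(p),p)\mid\beta\in B_\theta,\ p\in M\},\qquad A_\theta\cap\Gamma=B_\theta.
\end{equation}
With $\theta$ running over the rules, define
$$K_2=\langle K_1,\ s_\theta\mid[s_\theta,A_\theta]=1\rangle,\qquad A=\langle s_\theta\iv\Gamma s_\theta\text{ for all }\theta\rangle\le K_2,$$
$$K_3=\langle K_2,\ \kappa\mid[\kappa,A]=1\rangle.$$
The subgroup $A$ is finitely generated. It contains $B$, because $s_\theta$ commutes with $B_\theta$. Each of $F,\Gamma,K_1,K_2$ is a retract of the next group in the chain $F,\Gamma,K_1,K_2,K_3$. For $u\in F$ write $\tilde u=tut\iv$, and put
$$L=\langle\tilde F,\ \kappa\iv\tilde F\kappa\rangle\le K_3.$$

\begin{lemma}\label{forms}
\begin{enumerate}
\item The reduced word in $E$ for any $b\in B$ is a concatenation of words $t_xut_{x'}\iv$, where $u$ is the label of a path from $x$ to $x'$. If $b\in B_\theta$, each of these words is $d_e^{\pm1}$ for a $\theta$-edge $e$.
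\item Every $a\in A$ has a reduced expression
$$a=b_0(s_{\theta_1}\iv\gamma_1s_{\theta_1})b_1\cdots(s_{\theta_m}\iv\gamma_ms_{\theta_m})b_m,\qquad b_j\in B,\ \gamma_j\in\Gamma.$$
\item $A\cap\Gamma=B$ and $A\cap\tilde F=\tilde R_0$. The group $L$ is the free product of $\tilde F$ and $\kappa\iv\tilde F\kappa$ amalgamated over $\tilde R_0$.
\end{enumerate}
\end{lemma}

\proof (1) Write $b$ as a product of the least number of such words. No factor is trivial. No cancellation occurs between two factors, since otherwise their paths could be concatenated. For $B_\theta$, apply this to the subgraph of $\theta$-edges, which are pairwise disjoint.

(2) Take an expression of this form with the least $m$. By (\ref{Atheta}), if it is not reduced, then $\gamma_j\in B_{\theta_j}$, or $\theta_j=\theta_{j+1}$ and $b_j\in B_{\theta_j}$. In either case $m$ can be decreased.

(3) The first equality follows from (2) and Britton's lemma. The second follows from the first, from (1), and from Lemma \ref{machine}(1). The last claim follows from the second equality and Britton's lemma for $K_3$. \endproof

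Define $\varphi_0\colon F\to H$ by $y_1\mapsto y$ and $y_2\mapsto1$. It kills $R_0$. By Lemma \ref{forms}(3), there is a homomorphism $\varphi\colon L\to H$ with
$$\varphi(\tilde u)=\varphi_0(u),\qquad\varphi(\kappa\iv\tilde u\kappa)=1.$$
The group required in Theorem \ref{transfer} is
$$G=\langle K_3\times H,\ r\mid r\iv lr=l\varphi(l),\ l\in L\rangle.$$
We will show that it has the following finite presentation $\mathcal P$. The generators are those of $K_3$, the set $Y$, and $r$. The relators are those of $K_3$, the commutators of its generators with $Y$, and the $r$-relators
\begin{equation}\label{rrel}
r\iv\tilde y_1r=\tilde y_1y,\qquad[r,\tilde y_2]=[r,\kappa\iv\tilde y_1\kappa]=[r,\kappa\iv\tilde y_2\kappa]=1\qquad(y\in Y^{\pm1}).
\end{equation}

\section{Comparison of lengths}

The aim of this section is to prove that $K_3$ is good and that $(L,\varphi)$ is controlled.

\subsection{Lengths in $\Gamma$ and $K_1$}

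\begin{lemma}\label{E}
We have $|t_x|_\Gamma=O(|x|)$. If $g\in E$ and $|g|_\Gamma\le n$, then the reduced word for $g$ in the basis of $E$ has at most $n$ letters. Each of its prefixes has $\Gamma$-length at most $2n$, and $|x|=O(n)$ for each $t_x^{\pm1}$ in it.
\end{lemma}

\proof The first claim is Lemma \ref{orbits}(1). In a shortest word for $g$, move the generators of $M$ to the right. This gives a word with at most $n$ letters in the basis of $E$. Its letters $t_x$ have $x=ho$ with $|h|_M\le n$. Each of its prefixes differs from a prefix of the original word by an element of $M$ of length at most $n$. Every prefix of the reduced word is equal in $E$ to a prefix of this word. \endproof

\begin{lemma}\label{B}
If $b\in B$ and $|b|_\Gamma\le n$, then $b$ is a product of \PT{polynomially many} elements $d_e^{\pm1}$ such that the ends of each $e$ have size $O(n)$ and all initial products have $\Gamma$-length $O(n)$. If $b\in B_\theta$, only $\theta$-edges are needed.
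\end{lemma}

\proof Take the factorization in Lemma \ref{forms}(1). By Lemma \ref{E}, it has at most $n$ factors $t_xut_{x'}\iv$, each with $|x|+|x'|+|u|_F=O(n)$, and its initial products have length at most $2n$. This settles the case of $B_\theta$. In general, expand each factor along the path given by Lemma \ref{machine}(2). The initial products within a factor have the form $t_xu't_{x''}\iv$ with $|u'|_F+|x''|=O(n)$. \endproof

\begin{lemma}\label{K2}
Each $A_\theta$ is controlled in $K_1$. Hence $K_2$ is good.
\end{lemma}

\proof Suppose that $\beta\cdot(\iota_\theta(p),p)$ has length at most $n$. Then $|p|_M\le n$, so $|\beta|_\Gamma=O(n)$. Apply Lemma \ref{B} to $\beta$. By Lemma \ref{orbits}(3), each factor $d_e$ is the conjugate of $d_{e_\theta}$ by some $(\iota_\theta(p'),p')$ with $|p'|_M=O(n)$. So $d_e$, as well as $(\iota_\theta(p),p)$, is a word of length $O(n)$ in the generators of $A_\theta$. The last claim follows from Corollary \ref{good}. \endproof

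\subsection{Lengths in $K_2$}

\begin{lemma}\label{prefix}
Let $g=\gamma_0\sigma_1\gamma_1\cdots\sigma_m\gamma_m$ be a reduced expression in $K_2$ with all $\gamma_j\in\Gamma$, and let $|g|_{K_2}\le n$. Then $m\le n$, and $g=\gamma_0'\sigma_1\gamma_1'\cdots\sigma_m\gamma_m'$, where $\gamma_0'\in\gamma_0B$, $\gamma_j'\in B\gamma_jB$, and all prefixes $\gamma_0'\sigma_1\cdots\gamma_j'$ have length $O(n)$. In particular, $|\gamma_j'|_\Gamma=O(n)$.
\end{lemma}

\proof Compare the expression with a shortest word $h_0\sigma_1h_1\cdots\sigma_mh_m$. This gives $m\le n$. By (\ref{nf}) and (\ref{Atheta}),
$$h_0\sigma_1\cdots h_{j-1}=\gamma_0\sigma_1\cdots\gamma_{j-1}\,\beta_j\cdot(\iota_\theta(p_j),p_j),$$
where $\sigma_j=s_\theta^{\pm1}$ and $\beta_j\in B_\theta$. Apply the homomorphism $K_2\to M$ that kills $\Gamma$ and the stable letters and is the identity on the second factor of $K_1$. It shows that $|p_j|_M\le n$. Therefore $\gamma_0\sigma_1\cdots\gamma_{j-1}\beta_j$ has length $O(n)$. Since $\beta_j$ commutes with $\sigma_j$, we can take $\gamma_j'=\beta_j\iv\gamma_j\beta_{j+1}$, where $\beta_0=\beta_{m+1}=1$. The last claim holds because $\Gamma$ is a retract of $K_2$. \endproof

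\begin{lemma}\label{K3}
The subgroup $A$ is controlled in $K_2$. Hence $K_3$ is good.
\end{lemma}

\proof Let $a\in A$ have length at most $n$. Apply Lemma \ref{prefix} to the expression in Lemma \ref{forms}(2). The new expression has the same form, and its prefixes and its at most $n+1$ syllables have length $O(n)$. Each $s_\theta\iv\gamma_js_\theta$ is a word of length $O(n)$ in the generators of $A$. Expand each $b_j$ by Lemma \ref{B}. If $e$ is a $\theta$-edge in this expansion, then $d_e=s_\theta\iv d_es_\theta$ and $|d_e|_\Gamma=O(n)$. So $d_e$ is also a word of length $O(n)$ in the generators of $A$. All initial products of the resulting word have length $O(n)$. \endproof

\begin{lemma}\label{cosets}
Let $h=a\tilde ua'$, where $a,a'\in A$ and $u\in F$, and let $|h|_{K_2}\le n$. Then the double coset $R_0uR_0$ contains an element of length $O(n)$. If $a=1$, so does the coset $uR_0$.
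\end{lemma}

\proof We may assume that $u\notin R_0$, so that $\tilde u\notin B$. Multiply the expressions of Lemma \ref{forms}(2) for $a$ and $a'$ with $\tilde u$ between them. The middle syllable lies in $B\tilde uB$ and hence outside $B$, so the product is reduced. By Lemma \ref{prefix}, some $g=b\tilde ub'$ with $b,b'\in B$ has $\Gamma$-length $O(n)$. If $a=1$, then $b=1$.

Write $b=b_1\cdot t_xu_1t_o\iv$ as follows. If the reduced word for $b$ ends with $t_o\iv$, then $t_xu_1t_o\iv$ is its last factor in Lemma \ref{forms}(1). Otherwise $x=o$, $u_1=1$ and $b_1=b$. Write $b'=t_ou_2t_{x'}\iv\cdot b_2$ in the same way. Then $u_1$ labels a path from $x$ to $o$, $u_2$ labels a path from $o$ to $x'$, and
$$g=b_1\cdot t_x(u_1uu_2)t_{x'}\iv\cdot b_2.$$
The middle factor is not trivial, since $g\notin B$, and it does not cancel with $b_1$ or $b_2$. By Lemma \ref{E}, $|x|$, $|x'|$ and $|u_1uu_2|_F$ are $O(n)$.

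By Lemma \ref{machine}(3), there are paths from $x$ to $o$ and from $o$ to $x'$ with labels $u_1'$ and $u_2'$ of length $O(n)$. If $b=1$, take $u_1'=1$. The elements $(u_1')\iv u_1$ and $u_2(u_2')\iv$ label closed paths at $o$ and so lie in $R_0$. The required element is $(u_1')\iv(u_1uu_2)(u_2')\iv$. \endproof

\subsection{Lengths in the double}

\begin{lemma}\label{L}
The pair $(L,\varphi)$ is controlled in $K_3$.
\end{lemma}

\proof Let $l\in L$ and $|l|_{K_3}\le n$. By Lemma \ref{forms}(3), $l$ has a reduced expression $\tilde u_0\kappa\iv\tilde u_1\kappa\tilde u_2\cdots\kappa\tilde u_m$ with $u_j\in F$. Let $h_0\kappa\iv h_1\kappa\cdots h_m$ be a shortest word for $l$. By (\ref{nf}), there are $a_j\in A$, with $a_0=a_{m+1}=1$, such that
\begin{equation}\label{hj}
h_0\kappa\iv\cdots h_j=\tilde u_0\kappa\iv\cdots\tilde u_j\,a_{j+1},\qquad h_j=a_j\iv\tilde u_ja_{j+1}.
\end{equation}
Since $\varphi_0$ kills $R_0$, Lemma \ref{cosets} gives $|\varphi_0(u_j)|_H=O(|h_j|)$. Summing, we get
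\begin{equation}\label{sum}
\sum_j|\varphi_0(u_j)|_H=O(n).
\end{equation}

Killing $\kappa$ in (\ref{hj}), we obtain $h_0\cdots h_j=\tilde u_0\cdots\tilde u_ja_{j+1}$, and the left side has length at most $n$. By the second part of Lemma \ref{cosets}, there is $\rho_{j+1}\in R_0$ with $|u_0\cdots u_j\rho_{j+1}|_F=O(n)$. For $j=m$ we can take $\rho_{m+1}=1$, because the retraction onto $F$ sends $\tilde u$ to $u$. Put $\rho_0=1$, and replace $u_j$ by $\rho_j\iv u_j\rho_{j+1}$ and $a_j$ by $\tilde\rho_j\iv a_j$. This preserves $l$, (\ref{hj}) and (\ref{sum}).

Now all products $u_0\cdots u_j$ have length $O(n)$. Hence so do all $u_j$, all $a_{j+1}=(\tilde u_0\cdots\tilde u_j)\iv h_0\cdots h_j$, and, by (\ref{hj}), all prefixes $\tilde u_0\kappa\iv\cdots\tilde u_j$. Spell each $u_j$ as a reduced word. This writes $l$ as a product of $O(n^2)$ generators of $L$ whose initial products have length $O(n)$ in $K_3$. Their images under $\varphi$ have length $O(n)$ by (\ref{sum}). \endproof

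\section{Spaces of words}

\subsection{Rewriting in $G$}

{\bf Proof of Theorem \ref{transfer}.} Let $w\in R$. Let $W$ be the word $\tilde w_1\tilde w_2\iv$ written in the generators $\tilde y_i$, and let $W'$ be the same word in the generators $\kappa\iv\tilde y_i\kappa$. Both have length $O(|w|)$. They are equal in $K_3$, since $W\in\tilde R_0\le A$. Using only the relators of $\mathcal P$, we rewrite
$$w\ \to\ W\iv Ww\ \to\ W\iv r\iv Wr\ \to\ W\iv r\iv W'r\ \to\ W\iv W'\ \to\ 1.$$
The first step consists of free insertions. The second and fourth use (\ref{rrel}) and commutators. The third and fifth take place in $K_3$, which is good. So the space is $O(|w|)$. This proves (a), and shows that the relations of $H$ follow from $\mathcal P$. Hence $\mathcal P$ is a presentation of $G$.

By Lemma \ref{L}, Lemma \ref{pinch} applies to $G$ with $K=K_3$ and $Q=H$. It shows that $H$ is undistorted. It also gives (b), since the null words of $K_3$ have linear filling length.

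\PT{The same argument shows that the words of $R$ have polynomial area, and that a null word of length $n$ is freely equal to a product of polynomially many conjugates of relators of $\mathcal P$ and of null words of $H$ of length $O(n)$.} $\Box$

\subsection{Prescribed commutators}\label{comm}

Let $F_3$ be the free group on $a,b_0,b_1$. Regard a binary word $x$ as a word in $b_0,b_1$, and put
$$a_x=xax\iv,\qquad\tau_x=a_x\iv z\iv a_xz,$$
so that $|\tau_x|=4|x|+4$. Let $\mathcal X$ be a set of binary words, and let $g_x$ ($x\in\mathcal X$) be elements of a finitely generated group $Q$. The $a_x$ freely generate a free group, so
\begin{equation}\label{tau}
\langle F_3\times Q,\ z\mid\tau_x=g_x,\ x\in\mathcal X\rangle
\end{equation}
is an HNN extension of type (\ref{hnn}), with the infinite set $\Lambda=\{a_x\mid x\in\mathcal X\}$ and $\varphi(a_x)=g_x$. Exactly as in Lemma \ref{E}, an element of $\langle\Lambda\rangle$ of length $n$ in $F_3$ is a reduced word in at most $n$ letters $a_x^{\pm1}$, with prefixes of length at most $2n$. So if the $g_x$ lie in a finite set, the pair is controlled and Lemma \ref{pinch} applies.

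\begin{lemma}\label{area}
Let $Y=\{a,b_0,b_1,z,c\}$, let $n_x$ ($x\in\mathcal X$) be positive integers, and put
$$\hat H=\langle Y\mid c\text{ is central},\ \tau_x=c^{n_x}\ (x\in\mathcal X)\rangle.$$
Let $R$ be a set of words over $Y$ which is accepted in linear space and contains $c$. Suppose that the other words of $R$ are null in $\hat H$, and that every $\tau_x$ ($x\in\mathcal X$) is a consequence of $R$. Then there is a finitely presented group $G$ such that
\begin{enumerate}
\item the words of $R$ have linear filling length in $G$;
\item every null word of length $n$ can be rewritten to the empty word in space $O(n)$ using the relators of $G$ and the words $\tau_x$, $x\in\mathcal X$;
\item the area of $\tau_x$ in $G$ is at least $n_x$ for every $x\in\mathcal X$.
\end{enumerate}
\end{lemma}

\proof By assumption, $H=\langle Y\mid R\rangle$ equals $\langle Y\mid c,\ \tau_x\ (x\in\mathcal X)\rangle$. Build $K_3$, $L$ and $\mathcal P$ from the set $R\setminus\{c\}$, and add the relator $c$ to $\mathcal P$. The homomorphism $\varphi\colon L\to H$ is defined as before, and the proof of Theorem \ref{transfer} applies unchanged. This gives (1). For (2), a null word of $H$ is rewritten by deleting the letters $c^{\pm1}$ and applying Lemma \ref{pinch} to (\ref{tau}) with $Q=1$.

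By Remark \ref{central}, applied to (\ref{tau}) with $Q=\langle c\rangle\cong\mathbb Z$, the element $c$ has infinite order in $\hat H$. Since $R\setminus\{c\}$ is null in $\hat H$, the same formulas define $\varphi\colon L\to\hat H$. Apply Remark \ref{central} with $K=K_3$ and $Q=\hat H$. We get a group in which all relators of $G$ except $c$ hold, $c$ is central of infinite order, and $\tau_x=c^{n_x}$. So any expression of $\tau_x$ as a product of conjugates of relators of $G$ uses $c$ at least $n_x$ times. \endproof

\begin{prop}\label{exact}
For every $DTM$ with space function $f$, there is a finitely presented group $G$ with $\FL_G\preceq f$ and $f\preceq\log\delta_G$. In particular, $\FL_G\sim\FFL_G\sim\FFFL_G\sim f$.
\end{prop}

\proof For an accepted input $w$, let $m=m(w)\ge\max(1,|w|)$ be the space used, including the input. Let $\mathcal X$ consist of distinct binary codes $\langle w\rangle$ and $\langle w,j\rangle$, where $w$ is accepted and $0\le j<2^m$. We write $j$ with exactly $m$ digits, so $\langle w,j\rangle$ has length between $m$ and $O(m)$. The code $\langle w\rangle$ has length between $|w|$ and $O(|w|)$. Let $R$ consist of $c$ and the relations
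$$\tau_{\langle w,0\rangle}=c,\qquad\tau_{\langle w,j\rangle}=\tau_{\langle w,j-1\rangle}\,c\quad(j>0),\qquad\tau_{\langle w\rangle}=\tau_{\langle w,2^m-1\rangle}.$$
Each of these has length at least $m$, which leaves room to run the machine on $w$. So $R$ is accepted in linear space. Lemma \ref{area} applies with $n_{\langle w,j\rangle}=j+1$ and $n_{\langle w\rangle}=2^m$.

Lowering $j$ step by step and deleting $c$ each time, we see from part (1) of that lemma that $\tau_{\langle w,j\rangle}$ and $\tau_{\langle w\rangle}$ have filling length $O(m)$. By part (2), $\FL_G\preceq f$. By part (3), the word $\tau_{\langle w\rangle}$ of length $O(|w|)$ has area at least $2^{m(w)}$, so $f\preceq\log\delta_G$. The last claim follows from (\ref{known}). \endproof

\subsection{Proofs of main statements}

{\bf Proof of Theorem \ref{main}.} Let $Y$ be the given generating set of $H$, and add a new letter $c$. Let $R$ consist of $c$ and all words $uc^m$ such that the machine accepts $u$ in space at most $m$. Then $H=\langle Y\cup\{c\}\mid R\rangle$, and $R$ is accepted in linear space. Let $G_1$ be the group given by Theorem \ref{transfer}.

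Consider a null word of $H$ of length at most $n$. Delete the letters $c^{\pm1}$ and append $c^{f(n)}$. The result lies in $R$, so by Theorem \ref{transfer}(a) the original word has filling length $O(n+f(n))$ in $G_1$. By Theorem \ref{transfer}(b), $\FL_{G_1}\preceq f$.

Let $G_2$ be given by Proposition \ref{exact}, and put $G=G_1\times G_2$. Then $H$ is undistorted in $G$, and $\FL_G\preceq f$. Killing the generators of $G_1$ shows that $\delta_G\ge\delta_{G_2}$. By (\ref{known}), $f\preceq\FFFL_G\le\FFL_G\le\FL_G$. $\Box$

\medskip

{\bf Proof of Theorem \ref{time}.} Now $f$ is bounded by a polynomial, and the set $R$ above is accepted in linear space and polynomial time by one machine. Build $G_1$ using the clauses in braces. Then the null words of $H$ have polynomial area in $G_1$, and therefore so do all null words of $G_1$. $\Box$

\medskip

{\bf Proof of Theorem \ref{birget}.} Theorem \ref{main} gives (1)$\Rightarrow$(4), and (4)$\Rightarrow$(3) is clear. The implication (1)$\Rightarrow$(2) is in \cite{LP}.

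Reingold's theorem \cite{Rei} states that connectivity of two vertices in an undirected graph with $N$ vertices is decidable in deterministic space $O(\log N)$. Assume (3), and translate the input into a word $w$ in the generators of $G$. For $m=|w|,|w|+1,\dots$, consider the graph whose vertices are the words of length at most $m$ and whose edges are rewriting steps and cyclic shifts. It is undirected, it has $2^{O(m)}$ vertices, and adjacency is decidable in space $O(m)$. Test whether $w$ is connected to the empty word, and accept if it is. This $DTM$ accepts exactly the null words, in space $\preceq f$. So (3)$\Rightarrow$(1). The same argument for the graph of configurations of size at most $m$ gives (2)$\Rightarrow$(1). $\Box$

\medskip

{\bf Proof of Corollary \ref{realiz}.} By Proposition \ref{exact}, every space function of a $DTM$ is realized. Conversely, take $H=G$ in the previous proof and let the machine mark $m$ squares at stage $m$. Its space function is then equivalent to $\FFL_G$, or to $\FL_G$ if cyclic shifts are omitted. $\Box$

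\medskip

For the last two theorems we use two immediate properties of the subgroups $N_d$. A word with an $R$-rewriting of space $d$ to the empty word lies in $N_d(R)$. If all words of $R$ of length at most $d$ lie in $N_{d'}(R')$, then $N_d(R)\le N_{d+d'}(R')$.

\medskip

{\bf Proof of Theorem \ref{gap}.} Let $\mathcal X$ be the set of all non-empty binary words. For $x\ne1^m$ of length $m$, let $x^+$ be its successor in binary counting with $m$ digits. Let $R$ consist of $c$ and the relations
$$\tau_{0^m}=c,\qquad\tau_{x^+}=\tau_x^2.$$
Lemma \ref{area} applies with $n_x=2^i$, where $i$ is the number written by $x$. These relators have length at most $d=12m+12$. Since $N_d(R)$ is a subgroup, induction on $i$ shows that it contains $\tau_x$ for all $x$ of length $m$. By parts (1) and (2) of Lemma \ref{area}, $\Diam_G$ is linear. By part (3), the word $\tau_{1^m}$ of length $4m+4$ has area at least $2^{2^m-1}$. The remaining estimates follow from (\ref{known}). $\Box$

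\medskip

{\bf Proof of Theorem \ref{diam}.} The ``if'' part is known \cite{Bir}. The subgroup $N_d$ has $2^{O(d)}$ generators of length $O(d)$, and membership in it is decided by Stallings foldings \cite{St} in time polynomial in $2^d$ and the length of the word. One tries $d=1,2,\dots$ in turn.

For the converse, let $Y$ generate $H$. We may assume that the machine has one tape, with squares $0,1,2,\dots$, and that after accepting it stays on square $0$ in the accepting state. The {\it content} of a square is its symbol, together with the state if the head is there. The content of square $j$ at time $i>0$ is a function of the contents of squares $j-1,j,j+1$ at time $i-1$, where square $-1$ has a special constant content.

Identify the possible contents with elements of a large alternating group $S$. Every function $S^k\to S$ on a finite non-abelian simple group is given by a word with constants in $S$ \cite{MR}. Let $P(\xi_1,\xi_2,\xi_3)$ be such a word for the local rule of the machine. Let $P_0(\xi)$ be a word whose value is non-trivial exactly on the contents with the accepting state.

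For a word $u$ over $Y^{\pm1}$, a number $m>|u|$ and $0\le i,j<2^m$, let $x=\langle u,m,i,j\rangle$ be a binary code of length between $m$ and $O(m)$. Let $g_x\in S$ be the content of square $j$ at time $i$ on input $u$, and let $\mathcal X$ be the set of these codes.

Let $Y'$ be a copy of $Y$, and put $K=F(Y')*S$, with all elements of $S$ taken as generators. The kernel of $K\to S$ has finite index and is free on the elements $s\iv y's$. Map it to $H$ by sending $s\iv y's$ to $y$ if $s\ne1$, and to $1$ if $s=1$. This pair is controlled. Let $T$ be the corresponding extension (\ref{hnn}) of $K\times H$, with stable letter $r_0$. In $T$ we have
\begin{equation}\label{test}
[s\iv u's,r_0]=u\quad\text{if }s\ne1,\qquad[u',r_0]=1,
\end{equation}
where $u'$ is the copy of $u$ and $[g,h]=g\iv h\iv gh$. Let $H_1$ be the group (\ref{tau}) with $Q=T$. By Lemma \ref{pinch}, $H$ is undistorted in $T$, and $T$ is undistorted in $H_1$.

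Let $R$ consist of the following relations of $H_1$.
\begin{itemize}
\item[(i)] The multiplication table of $S$, the commutators of generators in the direct products $K\times H$ and $F_3\times T$, and the $r$-relators of $T$. These are finite in number.
\item[(ii)] For $x=\langle u,m,i,j\rangle$, the relation $\tau_x=g_x$ if $i=0$, and $\tau_x=P(\tau_{x_1},\tau_{x_2},\tau_{x_3})$ if $i>0$. Here $x_1,x_2,x_3$ code the squares $j-1,j,j+1$ at time $i-1$. The constant contents are substituted for the squares $-1$ and $2^m$; the latter is still blank at that time.
\item[(iii)] For $x=\langle u,m,2^m-1,0\rangle$, the relation $[P_0(\tau_x)\iv u'P_0(\tau_x),\,r_0]=1$.
\end{itemize}
The relations (iii) hold by (\ref{test}), since $P_0(g_x)\ne1$ implies that $u=1$ in $H$. The set $R$ is accepted in linear space, because no computation has to be run in order to recognize these relations.

We claim that $\tau_xg_x\iv\in N_{O(m)}(R)$ for every $x=\langle u,m,i,j\rangle$. Choose $d=O(m)$ exceeding the lengths of the relators (i) and of the relators (ii) for the given $u$ and $m$. Let $\Sigma$ be the free group on the letters of $S$, and let $N$ be generated by the conjugates of these relators by all elements of $\Sigma$. Then $N$ is normal in $N\Sigma$, and the multiplication table holds in $N\Sigma/N$. By induction on $i$, each $\tau_x$ lies in $N\Sigma$ and equals $g_x$ modulo $N$.

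The kernel of $\Sigma\to S$ is finitely generated, so it lies in $N_C(R)$ for a constant $C$. Every element of $\Sigma$ is the product of an element of this kernel and one letter. Hence $N\le N_{d+C+1}(R)$, and the claim is proved.

Now let $u$ be a null word of $H$ of length at most $n$. Choose $m>n$ such that $u$ is accepted by time $2^m-1$; as a function of $n$, we can take $m\preceq f$. By the claim, the letters of $P_0$ being fixed, we may replace $\tau_x$ by $g_x$ in the relator (iii) modulo $N_{O(m)}(R)$. The result can be rewritten by the relators (i), in space $O(n)$, first to $[s\iv u's,r_0]$ with $s=P_0(g_x)\ne1$, and then to $u$. Thus $u\in N_{O(m)}(R)$.

Apply Lemma \ref{pinch} to $H_1$ and then to $T$. It shows that a null word of $H_1$ of length $n$ can be rewritten to the empty word in space $O(n)$ using the relators (i), the words $\tau_xg_x\iv$, and the null words of $H$. By what we have proved, it lies in $N_{d(n)}(R)$ for some function $d\preceq f$. In particular, $R$ defines $H_1$. Let $G$ be the group given by Theorem \ref{transfer} for this presentation of $H_1$. Parts (b) and (a) of that theorem give $\Diam_G\preceq f$, and $H$ is undistorted in $G$. $\Box$

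\begin{thebibliography}{BORS}

\bibitem[AC]{AC} S. Aanderaa, D. E. Cohen, Modular machines and the Higman--Clapham--Valiev embedding theorem, in: Word Problems II, North-Holland, 1980.

\bibitem[Ba]{Bar} D. A. Barrington, Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$, J. Comput. System Sci. 38 (1989).

\bibitem[BMS]{BMS} G. Baumslag, C. F. Miller III, H. Short, Isoperimetric inequalities and the homology of groups, Invent. Math. 113 (1993).

\bibitem[Bi]{Bir} J.-C. Birget, Functions on groups and computational complexity, Internat. J. Algebra Comput. 14 (2004); arXiv:math/0202124.

\bibitem[BORS]{BORS} J.-C. Birget, A. Yu. Olshanskii, E. Rips, M. V. Sapir, Isoperimetric functions of groups and computational complexity of the word problem, Ann. of Math. 156 (2002).

\bibitem[BR]{BR} M. R. Bridson, T. R. Riley, Free and fragmenting filling length, J. Algebra 307 (2007); arXiv:math/0512162.

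\bibitem[BCS]{BCS} J. Burillo, S. Cleary, M. Stein, Metrics and embeddings of generalizations of Thompson's group $F$, Trans. Amer. Math. Soc. 353 (2001).

\bibitem[Co]{Co} D. E. Cohen, Isodiametric and isoperimetric inequalities for group presentations, Internat. J. Algebra Comput. 1 (1991).

\bibitem[Cr]{Cr} W. Craig, On axiomatizability within a system, J. Symbolic Logic 18 (1953).

\bibitem[DR]{DR} P. Dani, T. Riley, The distortion of finitely generated subgroups in hyperbolic groups, arXiv:2611.26326.

\bibitem[Ge]{Ge} S. M. Gersten, The double exponential theorem for isodiametric and isoperimetric functions, Internat. J. Algebra Comput. 1 (1991).

\bibitem[GR]{GR} S. M. Gersten, T. R. Riley, Filling length in finitely presentable groups, Geom. Dedicata 92 (2002).

\bibitem[Gr]{Gr} M. Gromov, Asymptotic invariants of infinite groups, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[Gu]{Gu} V. S. Guba, The Dehn function of Richard Thompson's group $F$ is quadratic, Invent. Math. 163 (2006).

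\bibitem[H]{Hig} G. Higman, Subgroups of finitely presented groups, Proc. Roy. Soc. London Ser. A 262 (1961).

\bibitem[LP]{LP} H. R. Lewis, C. H. Papadimitriou, Symmetric space-bounded computation, Theoret. Comput. Sci. 19 (1982).

\bibitem[LS]{LS} R. C. Lyndon, P. E. Schupp, Combinatorial Group Theory, Springer, 1977.

\bibitem[MR]{MR} W. D. Maurer, J. L. Rhodes, A property of finite simple non-abelian groups, Proc. Amer. Math. Soc. 16 (1965).

\bibitem[MT]{MT} R. McKenzie, R. J. Thompson, An elementary construction of unsolvable word problems in group theory, in: Word Problems, North-Holland, 1973.

\bibitem[O]{O} A. Yu. Olshanskii, Space functions of groups, arXiv:1009.3580.

\bibitem[OS]{OS} A. Yu. Olshanskii, M. V. Sapir, Length and area functions on groups and quasi-isometric Higman embeddings, Internat. J. Algebra Comput. 11 (2001).

\bibitem[P]{Pa} P. Papasoglu, On the asymptotic cone of groups satisfying a quadratic isoperimetric inequality, J. Differential Geom. 44 (1996).

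\bibitem[Re]{Rei} O. Reingold, Undirected connectivity in log-space, J. ACM 55 (2008).

\bibitem[Ri1]{Ril1} T. R. Riley, Higher connectedness of asymptotic cones, Topology 42 (2003).

\bibitem[Ri2]{Ril2} T. R. Riley, Filling functions, arXiv:math/0603059.

\bibitem[St]{St} J. R. Stallings, Topology of finite graphs, Invent. Math. 71 (1983).

\bibitem[W]{W} F. Wagner, Quasi-isometric Higman embeddings and the Dehn function, arXiv:2509.17841.

\end{thebibliography}

\end{document}
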